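# Three-spheres without constant mean curvature two-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $H>0$ we construct a smooth metric on $S^3$, and on every closed orientable three-manifold, that contains no immersed or branched two-sphere of constant mean curvature $H$. This disproves two conjectures of Mazurowski and Zhou. It also shows that "almost every $H$" cannot be improved to "every $H$" in the existence theorem of Cheng and Zhou, and that the constant in their Ricci curvature criterion is optimal. The method also gives a quadratic polynomial on the round three-sphere that is not the mean curvature of any two-sphere. Finally, it shows that barriers do not force a sphere of prescribed mean curvature in $\mathbb R^3$, contrary to a statement of Gerhardt.

## 1. Introduction

The mean curvature of a surface $\Sigma$ with unit normal $\nu$ is $\operatorname{div}_\Sigma\nu$, the sum of the principal curvatures. Let $h$ be a smooth function on an oriented Riemannian three-manifold $M$. An **$h$-surface** is a nonconstant, smooth, weakly conformal map $u$ from a connected Riemann surface $\Sigma$ to $M$ that satisfies, in conformal coordinates,
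$$\nabla_1u_1+\nabla_2u_2=-h(u)\,u_1\times u_2. \tag{1}$$
These are the branched immersions of mean curvature $h$. When $\Sigma=S^2$ we speak of an **$h$-sphere**. An immersed sphere with mean curvature $h$ for either of its unit normals can be parametrized as an $h$-sphere, so sign conventions do not affect nonexistence statements.

### Previous results

Yau [Y, Problem 59] asked when a function on $\mathbb R^3$ is the mean curvature of a closed surface of prescribed genus. Bakelman–Kantor [BK] and Treibergs–Wei [TW] found spheres between barriers under a monotonicity condition on $h$. Gerhardt [G, Theorem 0.3] stated that star-shaped barriers alone suffice, in any conformally flat metric.

In a closed three-manifold, Zhou and Zhu [ZZ] found a closed surface of every constant mean curvature $H$, with no control of the genus. The basic question with control of the genus is whether every Riemannian $S^3$ contains an $H$-sphere. The answer is yes for $H=0$ [SU, Sm] and for homogeneous metrics [MMPR], and there are small spheres with $H$ large [Ye, PX]. Rosenberg and Smith [RS] conjectured that embedded $H$-spheres exist in positive curvature. This fails in some Berger spheres, where the $H$-spheres exist but intersect themselves [To]. The best general result is the following.

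**Theorem (Cheng–Zhou [CZ, Theorem 1.1 and Remark 1.3]).** *Every Riemannian $S^3$ contains an $H$-sphere for almost every $H>0$. It contains one for every $H>0$ such that $\operatorname{Ric}>-H^2/2$.*

Gao–Zhu [GZ] extended the method to higher codimension. Gaia–Li [GL] obtained surfaces of genus at most the Heegaard genus, again for almost every $H$. The expected full statement is recorded by Mazurowski and Zhou (see also [Z]).

**Conjecture [MZ, Conjecture 1.5].** *For every $H>0$ and every metric on $S^3$ there is an immersed two-sphere of constant mean curvature $H$.*

Their Conjecture 1.6, the analogue of Arnold's conjecture on closed magnetic geodesics, predicts at least two such spheres.

### New results

Both conjectures are false, even if branch points are allowed.

**Theorem A.** *Let $M$ be a closed connected orientable three-manifold, for example $S^3$, and let $H,\varepsilon>0$. There is a smooth metric on $M$ with*
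$$\sec\ \ge\ -(1+\varepsilon)\,H^2/4$$
*that contains no $H$-sphere.*

No bound on area or Morse index is assumed. These metrics have $\operatorname{Ric}\ge-(1+\varepsilon)H^2/2$. Hence "almost every" cannot be removed from the theorems of Cheng–Zhou and Gaia–Li, and the constant $1/2$ in the Ricci criterion cannot be increased.

On the unit sphere $S^3$, Sarnataro–Stryker [SS] found an embedded sphere of mean curvature $h$ for generic $h$ with $|h|\le0.547$, and Mazurowski–Zhou [MZ] found two. Both papers leave open whether embedded solutions can fail to exist for larger $h$. In fact even branched solutions can fail to exist.

**Theorem B.** *On the unit sphere $S^3\subset\mathbb C^2$ put $\tau=|z_2|^2-|z_1|^2$. For every $\lambda\ge0$ there is no $h_\lambda$-sphere, where*
$$h_\lambda=\frac{2\,(1+\sqrt{1+\lambda})\,\tau}{\sqrt{1+\lambda\tau^2}}.$$
*Here $h_0=4\tau$, and $\max|h_\lambda|\to2$ as $\lambda\to\infty$. Moreover, every closed oriented Riemannian three-manifold carries a smooth function $h$ for which there is no $h$-sphere.*

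**Theorem C.** *For every $C>0$ there is $h\in C^\infty(\mathbb R^3)$, with $h>C$ on $\{|p|=1\}$ and $h<-C$ on $\{|p|=2\}$, such that Euclidean $\mathbb R^3$ contains no $h$-sphere.*

For $C\ge2$ the two round spheres are barriers in the sense of [G]. Thus [G, Theorem 0.3] is false for $n=2$.

### The idea

We take a hyperbolic knot complement and replace its cusp by a thin solid torus. The metric is tuned so that the core carries Reeb foliations whose leaves have mean curvature exactly $H$.

Cooriented tangencies of an $H$-surface with these leaves are saddles, which bounds its total curvature in the core by a boundary integral. In the hyperbolic part its Gauss curvature is negative. An explicit one-form, built from the Gauss map and the flux of the invariant $H$-surfaces, joins the two estimates and gives $\chi(\Sigma)\le0$.

Counting saddle tangencies is a classical idea; see Hopf [Ho], Thurston [T2] and Gálvez–Mira [GM]. Rotational Reeb components with constant mean curvature leaves appear in Meeks–Pérez [MP]. Filling a cusp by a doubly warped tube is the construction behind the Gromov–Thurston $2\pi$ theorem [BH].

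## 2. Tangencies with a foliation

Let $u:\Sigma\to M$ be an $h$-surface. Equation (1) reads
$$\nabla_{\bar z}u_z+\tfrac{ih}{2}\,u_{\bar z}\times u_z=0 .$$
So $u_z$ is a holomorphic section for a smooth Cauchy–Riemann operator on $u^*TM\otimes\mathbb C$. By the Koszul–Malgrange theorem, near any point $u_z=z^m\xi$ with $\xi$ smooth and nonzero. The integer $m\ge0$ is the branching order.

Hence the normal $\nu=u_1\times u_2/|u_1\times u_2|$ and the oriented plane bundle $E=\nu^\perp$ extend smoothly over the branch points. In an oriented local trivialization of $E$, the map $du:T\Sigma\to E$ is multiplication by $z^m$.

Let $K$ and $d\Sigma$ be the Gauss curvature and area form. Then $K\,d\Sigma$ is the curvature form of $E$, so it is smooth. If $\Sigma$ is closed with total branching order $m(u)$, then
$$\int_\Sigma K\,d\Sigma=2\pi\big(\chi(\Sigma)+m(u)\big). \tag{2}$$

For a unit section $X$ of $E$ put $\omega_X=\langle\nabla X,\nu\times X\rangle$, so that $d\omega_X=-K\,d\Sigma$. Let $S\subset\Sigma$ be a compact subsurface. If $X$ is smooth near $\partial S$ and continuous off finitely many interior points, the Poincaré–Hopf formula gives
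$$\int_SK\,d\Sigma=2\pi\sum_p\operatorname{ind}_pX-\int_{\partial S}\omega_X. \tag{3}$$
All indices are taken in the bundle $E$.

An **$h$-field** on an open set $U\subset M$ is a locally Lipschitz unit vector field $N$ with the following property: through every point of $U$ passes a smooth surface, called a leaf, with unit normal $N$ and mean curvature $h$. For example, the unit normal of a smooth cooriented foliation is an $h$-field with $h=\operatorname{div}N$.

**Lemma 1.** *Let $N$ be an $h$-field on $U$, and let $Y\perp N$ be a continuous unit vector field on $U$. Let $u$ be an $h$-surface and $S\subset u^{-1}(U)$ a compact subsurface with smooth, possibly empty, boundary. Suppose that $\nu\ne N$ on $\partial S$ and that $N,Y$ are smooth near $u(\partial S)$. Where $\nu\neq N$, let*
$$X=Y-2\,\frac{\langle Y,N-\nu\rangle}{|N-\nu|^2}\,(N-\nu)$$
*be the image of $Y$ under the reflection exchanging $N$ and $\nu$. Then $X$ is a unit section of $E$, and*
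$$\int_SK\,d\Sigma\le-\int_{\partial S}\omega_X .$$

*Proof.* We may assume $S$ is connected. Let $p\in S$ be a point with $\nu=N$, and let $z$ be a conformal coordinate centred at $p$. The induced metric is $\varrho^2|dz|^2$ with $\varrho\asymp|z|^m$. Let $\mathsf d$ be the signed distance from a leaf through $u(p)$, with $\nabla\mathsf d=N$ on the leaf. Put $w=\mathsf d\circ u$, and let $G$ be the projection of $\nabla\mathsf d$ to $E$. Off the branch points, $G=\nabla^\Sigma w$ and
$$\Delta_\Sigma w=\operatorname{tr}_{\nu^\perp}\nabla^2\mathsf d-h\,\langle\nabla\mathsf d,\nu\rangle .$$
The right side is a smooth function of $(u,\nu)$ that vanishes when $\mathsf d=0$ and $\nu=\nabla\mathsf d$. Near $p$ it is therefore $O(|w|+|G|)$. Since $|\nabla_0w|=\varrho|G|$, the Euclidean derivatives in $z$ satisfy
$$|\Delta_0w|\le C(|w|+|\nabla_0w|).$$
By the Hartman–Wintner theorem [HW], either $w\equiv0$ near $p$, or the leading Taylor term of $w$ is $\operatorname{Re}(cz^n)$ with $c\neq0$ and $n\ge1$. In the first case $\nu=N$ near $p$.

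In the second case, $G=\varrho^{-2}du(\nabla_0w)$ has size $\asymp|z|^{n-1-m}$ and index $m+1-n$. This index is negative because $G(p)=0$. As $N$ is Lipschitz, its projection to $E$ satisfies
$$N^T=G+O(|w|)=G+o(|G|).$$
So $p$ is an isolated zero of $N^T$ with negative index. As $z\to0$,
$$\frac{N-\nu}{|N-\nu|}-\frac{N^T}{|N^T|}\to0 .$$
In a local oriented orthonormal frame of $E$ this gives $\arg X=2\arg N^T+\text{const}+o(1)$. Hence $\operatorname{ind}_pX<0$.

Thus every point of the closed set $\{\nu=N\}$ is either isolated or interior, so its interior is open and closed in $S$. If the interior is all of $S$, then $\partial S=\emptyset$ and $Y$ trivializes $E$, so $\int_SK\,d\Sigma=0$. Otherwise the set is finite, and (3) gives the claim. ∎

Taking $S=S^2$ and using (2), we obtain:

**Corollary 2.** *If $U$ carries an $h$-field $N$ with $N^\perp$ trivial, then $U$ contains no $h$-sphere.*

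A global $h$-field on a closed manifold forces $\int_Mh=\int_M\operatorname{div}N=0$. So Corollary 2 alone cannot prove Theorem A.

## 3. The metric

By scaling we may assume $H=2$. We then need $\sec\ge-1-\varepsilon$. Fix $\delta\in(0,1]$ such that $k=1+\delta$ satisfies $k^2+2\delta\le1+\varepsilon$.

By Myers' theorem [My] and Thurston's hyperbolization theorem, $M$ contains a knot whose complement has a complete hyperbolic metric of finite volume. For $S^3$ one can take the figure-eight knot. Scale this metric to curvature $-k^2$. Its end is a cusp
$$(-\infty,0]\times\mathbb R^2/\Gamma,\qquad d\tilde r^2+e^{2k\tilde r}g_{\mathbb R^2}.$$
We may assume that $\Gamma$ is generated by the meridian $(\ell,0)$ and a vector $(\ell_1,\ell_2)$, with $\ell,\ell_2>0$. Let $M_0$ be the compact manifold left after removing $\{\tilde r<0\}$.

We fill in $M_0$ with a quotient of the tube
$$g=dr^2+a(r)^2dx^2+b(r)^2dy^2,\qquad 0\le r\le R,\quad x\in\mathbb R/2\pi\mathbb Z,\quad y\in\mathbb R,$$
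where $(r,x)$ are polar coordinates on a disc. The curvature operator of $g$ has eigenvalues
$$-a''/a,\qquad -b''/b,\qquad -a'b'/(ab).$$
Put
$$A=ab,\qquad V(r)=\int_0^rA .$$
The constants are chosen in the order $L,R,\alpha,\rho$. The first, $L\ge1$, is large and depends only on $\varepsilon$.

**The outer part, $r\ge L+1$.** Choose a smooth function $\kappa$ with $\kappa=1$ on $[L+1,L+2]$, $\kappa=k$ on $[L+3,\infty)$, and $0\le\kappa'\le2\delta$. Let $f'=\kappa f$, with $f=e^r/2$ on $[L+1,L+2]$. Choose
$$R\ge L+5+100\,\delta^{-2}\quad\text{so large that}\quad\alpha:=\frac{\ell}{2\pi f(R)}<1 .$$
Set $a=\alpha f$ and $b=f$. The curvature eigenvalues are $-\kappa^2$ and $-\kappa^2-\kappa'$, both at least $-1-\varepsilon$.

**The inner part, $r\le L$.** For small $\rho>0$ take $a=a_0$ and $b=b_0$, where
$$a_0=\alpha\sinh r+(1-\alpha)\rho\tanh(r/\rho),\qquad b_0=\cosh r .$$
The metric is smooth at the axis, because $a_0$ is odd, $a_0'(0)=1$ and $b_0$ is even. We have $a_0''\le a_0$ and $b_0''=b_0$. Also $a_0/\sinh r$ is decreasing, so $a_0'/a_0\le\coth r=b_0/b_0'$. Hence $\sec\ge-1$ here.

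**The transition, $L\le r\le L+1$.** Define
$$v_0=\frac8\alpha e^{-2r}\int_0^ra_0b_0,\qquad w_0=\frac{a_0}{\alpha b_0}.$$
As $\rho\to0$, these converge smoothly on $[\frac12,L+1]$ to $(1-e^{-2r})^2$ and $\tanh r$. Fix $\rho$ so small that $v_0<1$ and $v_0'>0$ on that interval, and
$$\|1-v_0\|_{C^3[L,L+1]}+\|1-w_0\|_{C^3[L,L+1]}\le C_0e^{-2L}$$
with an absolute constant $C_0$.

Let $\zeta$ be a fixed smooth nonincreasing function, equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$. Put
$$v=1-\zeta(r-L)(1-v_0),\qquad w=1-\zeta(r-L)(1-w_0),$$
$$a=\frac\alpha2e^r\sqrt{(v+v'/2)\,w},\qquad b=\frac12e^r\sqrt{(v+v'/2)/w}.$$
These formulas say that $ab=(\frac\alpha8e^{2r}v)'$ and $a/b=\alpha w$. So they agree with the inner part near $r=L$ and with the outer part near $r=L+1$. The curvatures are $-1+O(e^{-2L})$ with an absolute constant. We fix $L$ so that they are at least $-1-\varepsilon$.

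**Gluing.** Divide the tube by the screw motion
$$(x,y)\mapsto\big(x+2\pi\ell_1/\ell,\ y+\ell_2/f(R)\big).$$
The quotient is a solid torus $W$. Near $r=R$ it is isometric to the cusp near $\tilde r=0$, and the meridians correspond. So $M_0\cup W$ is diffeomorphic to $M$ and carries a smooth metric with $\sec\ge-1-\varepsilon$. The open set
$$M_{\rm hyp}=M_0\cup\{r>L+3\}$$
has constant curvature $-k^2$. Put $e_1=\partial_x/a$ and $e_2=\partial_y/b$, and orient $M$ by $(e_1,e_2,\partial_r)$.

The essential property of the tube is
$$2V\le A\ \text{ on }[0,R],\qquad 2V=A\ \text{ on }[L+1,L+2]. \tag{4}$$
We check it on three intervals.

- On $[0,\frac12]$, $A$ is increasing, so $2V\le2rA\le A$.
- On $[\frac12,L+1]$, $V=\frac\alpha8e^{2r}v$, so $A-2V=\frac\alpha8e^{2r}v'$. Here $v'=\zeta v_0'-\zeta'(1-v_0)\ge0$, and $v'(L+1)=0$.
- On $[L+1,R]$, $(A-2V)'=2(\kappa-1)A$, which is nonnegative and vanishes on $[L+1,L+2]$.

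**Lemma 3.** *Let $q=2V/A$. The two vector fields*
$$N_\pm=q\,\partial_r\pm\sqrt{1-q^2}\;e_2$$
*are $h$-fields for $h\equiv2$ on $\{r<L+2\}$. Both equal $\partial_r$ for $r\ge L+1$.*

*Proof.* By (4), $0\le q\le1$, with $q=1$ on $[L+1,L+2]$. Near $r=0$ the function $q$ is smooth and odd, so $q\,\partial_r$ is smooth across the axis. The square root of a nonnegative smooth function is locally Lipschitz, so $N_\pm$ are locally Lipschitz.

Where $q<1$, the plane field $N_\pm^\perp$ is the kernel of the smooth closed form
$$dy\pm\frac{q\,dr}{b\sqrt{1-q^2}} .$$
Its leaves have mean curvature $\operatorname{div}N_\pm=(Aq)'/A=2$.

Where $q=1$, the function $A-2V$ has a minimum, so $A'=2A$. The torus $\{r=\text{const}\}$ then has normal $N_\pm=\partial_r$ and mean curvature $A'/A=2$. ∎

## 4. Proof of Theorem A

Theorem A follows from the next proposition, since for a sphere the left side of (5) is at least $4\pi$.

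**Proposition 4.** *In the metric of Section 3, every closed branched surface $u:\Sigma\to M$ of mean curvature $2$ satisfies*
$$2\pi\big(\chi(\Sigma)+m(u)\big)\le-\delta\,\operatorname{Area}\big(u^{-1}(M_{\rm hyp})\big). \tag{5}$$

We write $r$ also for $r\circ u$. By Sard's theorem, choose a regular value $r_*\in(L+1,L+2)$ of this function. Let $S=u^{-1}\{r\le r_*\}$ and $S'=\overline{\Sigma\setminus S}$. Either set may be empty.

### Step 1. Identities in the region $L+1\le r\le R$

Let $D$ be the flat connection for which $(e_1,e_2,\partial_r)$ is parallel. Since $a'/a=b'/b=\kappa$,
$$\nabla_ZY=D_ZY+\kappa\big(\langle Y,\partial_r\rangle Z-\langle Z,Y\rangle\partial_r\big). \tag{6}$$
Put $t=\langle\nu,\partial_r\rangle$ and $s=\sqrt{1-t^2}$. At unbranched points,
$$\Delta_\Sigma r=\kappa(1+t^2)-2t=(\kappa-1)(1+t^2)+(1-t)^2\ \ge\ \kappa-1. \tag{7}$$
By (6), $B:=D\nu=\nabla\nu-\kappa t\,\mathrm{Id}$ is a symmetric endomorphism of $E$, with trace
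$$\eta=2-2\kappa t .$$

Where $|t|<1$, write $\nu=t\,\partial_r+s\,e_\theta$, with
$$e_\theta=\cos\theta\,e_1+\sin\theta\,e_2,\qquad e_\theta'=-\sin\theta\,e_1+\cos\theta\,e_2 .$$
Then
$$E_1=s\,\partial_r-t\,e_\theta,\qquad E_2=\nu\times E_1=-e_\theta'$$
is an oriented orthonormal frame of $E$. Let $\vartheta^1,\vartheta^2$ be the dual coframe. From $D\nu=s^{-1}dt\,E_1-s\,d\theta\,E_2$ we get
$$dt=s\,(B_{11}\vartheta^1+B_{12}\vartheta^2),\qquad d\theta=-s^{-1}(B_{12}\vartheta^1+B_{22}\vartheta^2).$$
Also $dr=s\,\vartheta^1$ and $*dr=s\,\vartheta^2$, where $*$ is the Hodge star of $\Sigma$. Therefore
$$d\theta\wedge dt=\det B\;d\Sigma,\qquad d\theta\wedge dr=B_{22}\,d\Sigma. \tag{8}$$
Finally, (6) gives
$$\omega_{E_1}=t\,d\theta+\kappa*dr. \tag{9}$$

### Step 2. The core

On $\partial S$ the map $u$ is an immersion and $|t|<1$. We claim that
$$\int_SK\,d\Sigma\le-\int_{\partial S}\big[(1+t)\,d\theta+\kappa*dr\big]. \tag{10}$$

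An oriented plane bundle over a solid torus is trivial. So we can choose continuous unit fields $Y_\pm\perp N_\pm$ on $\{r<L+2\}$ that are smooth near $r=r_*$. Off the axis write
$$Y_\pm=\cos\gamma_\pm\,e_1+\sin\gamma_\pm\,N_\pm\times e_1$$
with circle-valued functions $\gamma_\pm$.

Along a small meridian circle, $Y_\pm$ is almost constant while $e_1$ turns once. Since $N_+=-N_-$ on the axis, $\gamma_+$ and $\gamma_-$ have opposite degrees on meridians. The cycle $u(\partial S)$ bounds in the solid torus $\{r\le r_*\}$, so in the torus $\{r=r_*\}$ it is homologous to a multiple of the meridian. Hence
$$\int_{\partial S}(d\gamma_++d\gamma_-)=0 .$$

Near $\partial S$ we have $N_\pm=\partial_r\neq\nu$. The reflection exchanging $\partial_r$ and $\nu$ sends $e_\theta$ to $E_1$ and fixes $e_\theta'=-E_2$. So it sends $Y_\pm$ to
$$X_\pm=\cos(\theta-\gamma_\pm)\,E_1+\sin(\theta-\gamma_\pm)\,E_2 .$$
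By (9),
$$\omega_{X_\pm}=(1+t)\,d\theta+\kappa*dr-d\gamma_\pm .$$
Apply Lemma 1 to $N_+$ and to $N_-$ and average the two inequalities. This proves (10).

### Step 3. A one-form on $S'$

On $[r_*,R]\times[-1,1]$ consider the flux function
$$F(r,t)=A(r)\,t-2V(r).$$
Since $A'=2\kappa A$,
$$F_r+\eta F_t=0. \tag{11}$$
By (4), $F(r,1)\ge0$, and $F=A\,(t-1)<0$ on the compact set $\partial S$. Also $F(r,-1)\le-A(r_*)$. So there is $\sigma>0$ such that $F\le-\sigma$ on $\partial S$ and on $\{t=-1\}$. The number $\sigma$ depends on $u$, but the estimates below do not depend on $\sigma$.

Put $\Lambda=50/\delta$ and choose smooth functions as follows.

- $\Theta$ is nondecreasing, with $\Theta=-1$ on $(-\infty,-1]$ and $\Theta=1$ on $[0,\infty)$.
- $\mu(r)$ equals $0$ for $r\le L+3$ and $1$ for $r\ge L+4$, with $0\le\mu'\le2$.
- $\psi(r)$ equals $\Lambda$ for $r\le L+4$ and $k$ for $r\ge R-1$, with $-\delta\le\psi'\le0$. This is possible by the choice of $R$.

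Define
$$P(r,t)=(1-\mu^2)\,\Theta(F/\sigma)+\mu^2t,\qquad \beta=(t-P)\,d\theta+(\kappa-\psi)*dr .$$

We have $P(r,\pm1)=\pm1$, so $t-P$ is a smooth multiple of $1-t^2$. The form $(1-t^2)\,d\theta=\nu_1d\nu_2-\nu_2d\nu_1$, where $\nu_i=\langle\nu,e_i\rangle$, is smooth. So is $*dr$, because the Hodge star on one-forms is conformally invariant. Thus $\beta$ is smooth, including at branch points and at points with $|t|=1$. It vanishes for $r\ge R-1$, and we extend it by zero to all of $S'$.

On $\partial S$ we have $P=-1$ and $\psi=\Lambda$. Moreover $\int_{\partial S}*dr\ge0$, since $r$ increases in the outward direction of $S$. Hence (10) and Stokes' theorem give
$$\int_SK\,d\Sigma\le-\int_{\partial S}\beta=\int_{S'}d\beta .$$
Therefore
$$\int_\Sigma K\,d\Sigma\le\int_{S'}(K\,d\Sigma+d\beta). \tag{12}$$

### Step 4. The pointwise estimate

We show that
$$K\,d\Sigma+d\beta\le0\ \text{ on }S',\qquad K\,d\Sigma+d\beta\le-\delta\,d\Sigma\ \text{ on }u^{-1}(M_{\rm hyp}). \tag{13}$$

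Over $M_0$ we have $\beta=0$, and the Gauss equation gives $K\le1-k^2\le-\delta$.

Next consider an unbranched point with $r_*\le r\le R$ and $|t|<1$. By (9), $\beta=\omega_{E_1}-P\,d\theta-\psi*dr$. Using (8), we get $K\,d\Sigma+d\beta=Q\,d\Sigma$, where
$$Q=P_t\det B+P_rB_{22}-\psi'(1-t^2)-\psi\,\Delta_\Sigma r .$$
We have $P_t\ge\mu^2\ge0$ and $\det B\le\eta B_{22}-B_{22}^2$. Hence
$$P_t\det B+P_rB_{22}\le(P_r+\eta P_t)B_{22}-\mu^2B_{22}^2. \tag{14}$$
By (11), the derivative of $\Theta$ drops out of $P_r+\eta P_t$:
$$P_r+\eta P_t=2\mu\mu'\big(t-\Theta(F/\sigma)\big)+\mu^2\eta .$$
Since $|\eta|\le6$, this is at most $14\mu$ in absolute value. So the right side of (14) is at most $14\mu|B_{22}|-\mu^2B_{22}^2\le49$, and it vanishes where $\mu=0$.

There are three ranges.

1. For $r_*\le r\le L+3$ we have $\mu=0$ and $\psi=\Lambda$. By (7), $Q\le-\Lambda(\kappa-1)\le0$.

2. For $L+3\le r\le L+4$ we have $\kappa=k$ and $\psi=\Lambda$. By (7), $Q\le49-\Lambda\delta=-1\le-\delta$.

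3. For $L+4\le r\le R$ we have $P=t$, $\kappa=k$ and $\psi\ge k$. Here $\det B\le\eta^2/4=(1-kt)^2$, while
$$\psi\,\Delta_\Sigma r\ge k\,\Delta_\Sigma r=(1-kt)^2+k^2-1 .$$
So $Q\le\delta-(k^2-1)\le-\delta$.

In the interior of the set $\{|t|=1\}$, the surface lies locally in a flat torus $\{r=\text{const}\}$, so $K=0$ and $\beta=0$. By (7), $\kappa=1$ there, so such points do not lie over $M_{\rm hyp}$.

We have now verified (13) on a dense set, and by continuity it holds everywhere. Combining (2), (12) and (13) gives (5). This proves Proposition 4 and Theorem A. ∎

## 5. Proofs of Theorems B and C

On the unit sphere write $z_1=e^{ix}\sin r$ and $z_2=e^{iy}\cos r$, with $0\le r\le\pi/2$. Then
$$g=dr^2+\sin^2r\,dx^2+\cos^2r\,dy^2,\qquad A=\tfrac12\sin2r,\qquad\tau=\cos2r .$$

### Proof of Theorem B

Put $c=\sqrt{1+\lambda}$ and
$$q=\frac{(1+c)\sin2r}{c+\sqrt{1+\lambda\tau^2}} .$$
Then $0\le q\le1$, with $q=1$ only at $r=\pi/4$, and $q\,\partial_r$ is smooth on $S^3$. Using $d\tau=-4A\,dr$, we find
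$$\int_0^rh_\lambda A\,dr=\frac{(1+c)(1-\tau^2)}{2\big(c+\sqrt{1+\lambda\tau^2}\big)}=Aq .$$

Let $N=q\,\partial_r+\sqrt{1-q^2}\,e$, where $e=\partial_y/\cos r$ for $r<\pi/4$ and $e=\partial_x/\sin r$ for $r>\pi/4$. This is a Lipschitz unit field on $S^3$. As in Lemma 3, off the torus $\{r=\pi/4\}$ it is normal to a smooth foliation with mean curvature $(Aq)'/A=h_\lambda$. On that torus, which is minimal, we have $N=\partial_r$ and $h_\lambda=0$.

So $N$ is an $h_\lambda$-field. Every plane bundle over $S^3$ is trivial, and Corollary 2 applies. Note that $\max|h_\lambda|=2+2/c$.

For the last assertion, recall that a closed oriented three-manifold is parallelizable. Every plane field on it is homotopic to the tangent field of a smooth foliation [T1]. So there is a cooriented foliation with trivial tangent bundle. Apply Corollary 2 to its unit normal $N$, with $h=\operatorname{div}N$. ∎

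### Proof of Theorem C

By Corollary 2, it suffices to find a smooth cooriented foliation of $\mathbb R^3$ whose mean curvature is greater than $C$ on $\{|p|=1\}$ and less than $-C$ on $\{|p|=2\}$.

*A foliation of $S^3$.* For $j>0$ choose a smooth function $\phi:[0,\frac\pi2]\to[0,\frac\pi2]$, symmetric about $\pi/4$, such that:

- $\phi=jr$ near $0$;
- $\phi-\pi/2$ vanishes to infinite order at $\pi/8$;
- $0<\phi<\pi/2$ on $(0,\frac\pi8)\cup(\frac\pi8,\frac\pi4]$.

Let $e$ be the normalized dual vector field of $dy$ for $r<\pi/8$, of $dx+dy$ for $\pi/8<r<3\pi/8$, and of $dx$ for $r>3\pi/8$. The field $\sin\phi\,\partial_r+\cos\phi\,e$ is smooth. On each of the three regions its orthogonal plane field is the kernel of a closed form. So it is normal to a smooth cooriented foliation $\mathcal F_j$ of $S^3$.

*Two spheres.* Let $Z_1\subset\{r<\pi/4\}$ be a smooth embedded sphere, invariant under rotation in $x$, that meets $\{r\le\pi/6\}$ in the two discs $y=\pm1$. For $0<r\le\pi/6$ the field $\partial_r$ is tangent to $Z_1$ and transverse to $\mathcal F_j$. For $r>\pi/8$ the same holds for $\partial_x$. So $Z_1$ is tangent to $\mathcal F_j$ only at the centres of the two discs. Near these points $\mathcal F_j$ has the cooriented defining function
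$$\varphi=y+\tfrac j2r^2+O(r^4).$$

Let $Z_2$ be the image of $Z_1$ under $z_1\leftrightarrow z_2$. In the same way it has exactly two tangencies, near which
$$\varphi=x-\tfrac j2\bar r^2+O(\bar r^4),\qquad\bar r=\tfrac\pi2-r .$$

The spheres $Z_1,Z_2$ bound disjoint balls. Fix a diffeomorphism $S^3\to\mathbb R^3\cup\{\infty\}$, independent of $j$, that takes $Z_i$ to $\{|p|=i\}$. From now on we use the Euclidean metric. Let $N$ be the unit normal of $\mathcal F_j$. The mean curvature of the leaves is
$$\tilde h=\frac{\operatorname{tr}_{N^\perp}\nabla^2\varphi}{|\nabla\varphi|} .$$
As $j\to\infty$, this tends to $+\infty$ at the tangencies with $Z_1$ and to $-\infty$ at those with $Z_2$. Fix $j$ so that the required strict inequalities hold at these four points.

*Correction along the spheres.* For $m>0$ choose $\gamma\in C_c^\infty(\frac12,3)$ with $\gamma(s)=\frac m2(s-1)^2$ near $1$ and $\gamma(s)=-\frac m2(s-2)^2$ near $2$. For each $m$ we can take $\gamma$ so small in $C^1$ that
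$$\Phi(p)=p+\gamma(|p|)\,N(p)$$
is a diffeomorphism of $\mathbb R^3$. Near $Z_i$, any local cooriented defining function $\varphi$ of $\mathcal F_j$ satisfies
$$\varphi\circ\Phi=\varphi\pm\tfrac m2|\nabla\varphi|\,(|p|-i)^2+O\big((|p|-i)^4\big),$$
with the plus sign for $i=1$. So along $Z_i$ the foliation $\Phi^*\mathcal F_j$ has mean curvature
$$h=\tilde h\pm m\big(1-\langle N,p/|p|\rangle^2\big).$$
The bracket is positive except at the four tangencies, where the inequalities already hold strictly. By compactness they hold on all of $Z_1$ and $Z_2$ when $m$ is large. ∎

**Remark.** The proof in [G] takes a limit of radial graphs, and its Lemma 4.3 asserts that certain radial parts of the limit have zero area. That lemma is proved by applying the product rule to the characteristic function of the complement of a Lebesgue null set. This step presupposes that the perimeter measure does not charge the null set, which is the assertion to be proved.

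## 6. What remains open

The metrics of Theorem A contain tori of mean curvature $H$. So they do not contradict the twin bubble conjecture [MZ], which allows any genus. They suggest a corrected problem: does every Riemannian $S^3$ contain, for every $H>0$, a branched sphere *or torus* of mean curvature $H$? The borderline case $\operatorname{Ric}\ge-H^2/2$ of the Cheng–Zhou criterion is also not decided here.

The functions in Theorem B change sign and are not generic. They show that the genericity assumption in [MZ, Conjecture 1.7] is necessary. We do not know whether a positive function on the round $S^3$ can fail to be the mean curvature of a sphere.
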